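\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Poissonian spectral correlations for perturbed harmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A three-dimensional harmonic oscillator with Diophantine frequencies, perturbed by a Schwartz potential $V$, has Poissonian pair correlation if and only if $\int V\ne0$. This condition is also sufficient in dimension four. For a smooth $d$-dimensional potential well with Diophantine frequencies and non-degenerate twist, we obtain Poissonian correlations up to order $\max(2,d-1)$ in an explicit range of energies.
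\end{abstract}

\maketitle

\section{Introduction}

Let $\xi_1\le\xi_2\le\dots$ be the eigenvalues of a quantum Hamiltonian, rescaled to have mean spacing one. Their correlation function of order $\ell\ge2$ assigns to a box $\mathcal I\subset\R^{\ell-1}$ the number
\[
R_{\ell,T}(\mathcal I)=\frac1T\#\bigl\{i_1,\dots,i_\ell\text{ distinct}:\ \xi_{i_1},\dots,\xi_{i_\ell}\le T,\ (\xi_{i_2}-\xi_{i_1},\dots,\xi_{i_\ell}-\xi_{i_1})\in\mathcal I\bigr\}.
\]
It is \emph{Poissonian} if $R_{\ell,T}(\mathcal I)\to\vol\mathcal I$ as $T\to\infty$ for every box. For the pair correlation, $\ell=2$, this means that $R_T(s):=R_{2,T}([-s,s])\to2s$ for every $s>0$.

Berry and Tabor \cite{BT} conjectured Poisson statistics for generic integrable systems, and singled out the harmonic oscillator
\[
H_0=-\tfrac12\Delta+\tfrac12(\omega_1^2x_1^2+\dots+\omega_d^2x_d^2),\qquad\omega\in(0,\infty)^d,
\]
as an exception. We prove that small perturbations of $H_0$ have Poissonian correlations, with no averaging over parameters.

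Write $|h|=\max_j|h_j|$, and call $\omega$ \emph{Diophantine} if for every $\epsilon>0$
\begin{equation}\label{eq:D}
|\omega\cdot h|\gg_\epsilon|h|^{1-\epsilon}\prod_{j=1}^d\max(1,|h_j|)^{-1}\qquad(h\in\Z^d\setminus\{0\}).
\end{equation}
This holds for almost every $\omega$, by the Borel--Cantelli lemma. By a theorem of Schmidt \cite{Sch70}, it also holds whenever the $\omega_j$ are algebraic and linearly independent over $\mathbb Q$. Put $c_\omega=(d!\,\omega_1\cdots\omega_d)^{-1}$.

\begin{thm}\label{thm:A}
Let $d\in\{3,4\}$, let $\omega$ be Diophantine, and let $V$ be a real Schwartz function on $\R^d$. Let $\lambda_i$ be the eigenvalues of $H=H_0+V$, and put $\xi_i=c_\omega\lambda_i^d$. If $\int V\ne0$, then the pair correlation is Poissonian. If $d=3$ and $\int V=0$, then it is not.
\end{thm}

For example, $-\frac12\Delta+\frac12(x_1^2+2x_2^2+3x_3^2)+te^{-x_1^2-x_2^2-x_3^2}$ has Poissonian pair correlation exactly when $t\ne0$.

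Our second result concerns the bottom of a general well. Let $U\in C^\infty(\R^d)$ be positive away from the origin, with $\liminf_{|x|\to\infty}U(x)>0$ and $U(x)=\frac12\sum\omega_j^2x_j^2+O(|x|^3)$. In action variables $y$, the Birkhoff normal form of the classical Hamiltonian is $\omega\cdot y+\frac12\langle By,y\rangle+O(|y|^3)$. The symmetric matrix $B$ is called the \emph{twist}.

\begin{thm}\label{thm:B}
Let $d\ge2$, let $\omega$ be Diophantine, and assume that $\det B\ne0$. Let $\lambda_i$ be the eigenvalues of $-\frac{\hbar^2}2\Delta+U$ up to $\hbar^\gamma$. Put $\xi_i=c_\omega(\lambda_i/\hbar)^d$ and $T=c_\omega\hbar^{d(\gamma-1)}$, and let $\hbar\to0$. If
\[
\frac{d-1}d<\gamma<\frac d{d+1},
\]
then the correlations of all orders $2\le\ell\le\max(2,d-1)$ are Poissonian. If $\frac d{d+1}<\gamma<1$, then the pair correlation is not Poissonian.
\end{thm}

The twist condition holds, for instance, for $U=\frac12\sum\omega_j^2x_j^2+(\sum x_j^2)^2$. Neither theorem assumes that the operator is separable or that the classical flow is integrable.

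These are cases of the Berry--Tabor prediction for correlations of bounded order. We do not obtain the gap distribution, and we do not claim that the exponent $(d-1)/d$ is sharp.

\subsection{Background}

The non-Poissonian spacings of $H_0$ were analysed by Pandey, Bohigas and Giannoni \cite{PBG}, Bleher \cite{Bl}, and Haynes and Roeder \cite{HR}.

Many results in favour of the Berry--Tabor conjecture involve random parameters. Sinai \cite{Si} obtained a Poisson law for lattice points near a random curve. Sarnak \cite{Sa} proved Poissonian pair correlation for almost every flat two-torus, and VanderKam \cite{VK} treated correlations of order $\ell$ for almost every flat torus of dimension at least $2\ell$. Aistleitner, Blomer and Radziwi\l\l{} \cite{ABR} studied the triple correlation of two-tori on average.

For individual systems, Poissonian pair correlation is known under Diophantine conditions for flat two-tori (Eskin, Margulis and Mozes \cite{EMM}) and for tori with flux (Marklof \cite{Ma1,Ma2}, Margulis and Mohammadi \cite{MM}). It was recently proved for three-dimensional boxes (Kim, Marklof and Welsh \cite{KMW}) and for the three-particle Sutherland model (Lutsko \cite{Lu}). All these systems are exactly solvable, their eigenvalues are values of a quadratic polynomial, and the proofs use unipotent dynamics.

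To our knowledge, Theorem \ref{thm:A} is the first such result for an explicit Schr\"odinger operator that is not exactly solvable. We also know of no earlier explicit Schr\"odinger operators with Poissonian correlations of order three or more, which Theorem \ref{thm:B} provides for $d\ge4$.

\subsection{Outline of the argument and organisation of the paper}

Section \ref{sec:aux} collects Diophantine estimates and bounds for matrix elements. In Section \ref{sec:nf} we label the eigenvalues of $H$ by $n\in\N^d$ and show that $V$ shifts them by about $\kappa(n_1\cdots n_d)^{-1/2}$, where $\kappa$ is a positive multiple of $\int V$. The method is the usual removal of off-diagonal terms by unitary conjugations.

At energy $L$, the shift has size $L^{-d/2}$ and the mean spacing is $L^{1-d}$. For $d\ge3$ the shift is therefore much larger than the spacing. For $d\le4$, a unit step in $n$ changes the shift by at most a bounded number of spacings. This explains the dimensions in Theorem \ref{thm:A}.

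In Section \ref{sec:bulk} we count pairs of labels $n,n+h$ by fixing $h$ and summing over $n$. Yesha \cite{Ye} organises the count in this way for the sequence $\alpha n+\beta\log n$ modulo one. The sum over $n$ plays the part of the random shift in the work of Cheng, Lebowitz and Major \cite{CLM}. Section \ref{sec:small} bounds the remaining pairs by adapting \cite[Lemmas 5.1 and 5.2]{Ye}. The two theorems are proved in Sections \ref{sec:A} and \ref{sec:B}.

\section{Auxiliary lemmas}\label{sec:aux}

Throughout, $d\ge2$, $\omega$ is Diophantine, $\N=\{1,2,\dots\}$, and $h'=(h_1,\dots,h_{d-1})$. The number $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\epsilon$, $\omega$ and the potential.

Fix an index $k$ and numbers $1\le N_j\le N$ for $j\ne k$. If $h\in\Z^d\setminus\{0\}$ and $|h_j|\le N_j$ for $j\ne k$, then
\begin{equation}\label{eq:sep}
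|\omega\cdot h|\gg N^{-\epsilon}\prod_{j\ne k}N_j^{-1}.
\end{equation}
This is trivial if $|h_k|$ exceeds a large multiple of $N$, and otherwise follows from \eqref{eq:D}.

\begin{lem}\label{lem:lat}
Let $1\le N_1,\dots,N_{d-1}\le N$, $\tau>0$ and $A=\tau N_1\cdots N_{d-1}$. Let $\Lambda$ be the lattice, of covolume $\omega_d/A$, formed by the vectors
\[
v(h)=\Bigl(\frac{h_1}{N_1},\dots,\frac{h_{d-1}}{N_{d-1}},\frac{\omega\cdot h}\tau\Bigr),\qquad h\in\Z^d.
\]
\begin{enumerate}
\item[(i)] There are $O(1+N^\epsilon A)$ vectors $v\in\Lambda$ with $|v|\le1$.
\item[(ii)] Suppose that $1\le A\le\min_jN_j^d$. Then $\Lambda=A^{-1/d}G\Z^d$ with $\|G\|,\|G^{-1}\|\ll N^\epsilon$. In particular, nonzero vectors of $\Lambda$ have length $\gg N^{-\epsilon}A^{-1/d}$, and $\Lambda$ has a fundamental cell of diameter $\ll N^\epsilon A^{-1/d}$. Moreover, for $0<\rho\ll1$,
\begin{equation}\label{eq:recip}
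\sum_{v\in\Lambda,\ 0<|v|\le\rho}\frac1{A|v|}\ll\rho+N^\epsilon A^{-1/d}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:sep}, the last coordinates of the vectors in (i) are $\gg N^{-\epsilon}/A$ apart. This proves (i).

For (ii), let $r_0=A^{-1/d}$, so that $r_0N_j\ge1$. If $h\ne0$ and $|h_j|\le r_0N_j$ for $j<d$, then \eqref{eq:sep} gives $|\omega\cdot h|/\tau\gg N^{-\epsilon}r_0^{1-d}/A=N^{-\epsilon}r_0$. Thus all nonzero vectors have length $\gg N^{-\epsilon}r_0$. The lengths in a reduced basis have product $\asymp r_0^d$, so each is $\ll N^\epsilon r_0$. This gives $G$. It follows that $O(A(r+N^\epsilon r_0)^d)$ vectors have length at most $r$. Summing over dyadic $r$ with $N^{-\epsilon}r_0\ll r\ll\rho$ gives \eqref{eq:recip}.
\end{proof}

The eigenvalues of $H_0$ are $\mu_0(n)=\omega\cdot n-\frac12\sum\omega_j$ with $n\in\N^d$. We need the following form of the familiar fact that they are not Poissonian.

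\begin{lem}\label{lem:H0}
The pair correlation of the numbers $\xi^0_n=c_\omega\mu_0(n)^d$ is not Poissonian.
\end{lem}

\begin{proof}
Write $T=c_\omega L^d$ and $z_h=L^{d-1}\omega\cdot h$, and consider the lattice of vectors $(h'/L,z_h)$. Suppose first that, along some sequence $L\to\infty$, it contains nonzero vectors tending to zero. For such $h$, all but $o(T)$ of the labels $n$ with $\xi_n^0\le T$ give an admissible pair with $\xi^0_{n+h}-\xi^0_n=o(1)$. Hence $\limsup R_T(s)\ge1$ for every $s>0$.

Otherwise the lattices are uniformly discrete. Only differences $|h|\ll L$ occur, so every unit interval contains $O(1)$ of the numbers $z_h$. Along a subsequence there is then $s_0>0$ such that each $z_h$ is either $o(1)$ or of modulus at least $s_0$.

Differences of the first kind contribute equally to $R_T(s)$ and $R_T(2s)$. For $h$ of the second kind, $|\xi^0_{n+h}-\xi^0_n|\le2s$ forces $|n|^{d-1}\ll sL^{d-1}/|z_h|$, which leaves $O(T(s/|z_h|)^{d/(d-1)})$ labels. Summing over $h$ gives $R_T(2s)-R_T(s)\ll_{s_0}s^{d/(d-1)}$. For small $s$, this excludes the limit $2s$.
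\end{proof}

After the substitution $x_j\mapsto x_j/\sqrt{\omega_j}$, which multiplies $\int V$ by a positive number, we have $H_0=\frac12\sum\omega_j(-\partial_j^2+x_j^2)$. Its eigenfunctions are $\prod_j\phi_{n_j}(x_j)$, where $\phi_n$ is the normalised Hermite function of degree $n-1$. We identify operators with their matrices in this basis. For a matrix $X$ and a function $\mu$ on $\N^d$, put
\[
(\delta_jX)_{mn}=X_{m+e_j,n+e_j}-X_{mn},\qquad\delta_j\mu(n)=\mu(n+e_j)-\mu(n).
\]
We also write
\begin{gather*}
n_*=\min_jn_j,\qquad p(n)=(n_1\cdots n_d)^{1/2},\qquad w=w(m,n)=1+\sum_j|\sqrt{m_j}-\sqrt{n_j}|,\\
\kappa=(\sqrt2\pi)^{-d}\int V,\qquad Z(x)=\kappa\,(x_1\cdots x_d)^{-1/2}.
\end{gather*}
Note that
\begin{equation}\label{eq:w}
w(m,n)\le w(m,k)w(k,n),\qquad m_j\le w^2n_j,\qquad|m_j-n_j|\le w^2\sqrt{n_j}.
\end{equation}

\begin{lem}\label{lem:V}
For every Schwartz function $V$ and every $M>0$,
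\begin{gather}
V_{mn}\ll_M\frac{w^{-M}}{p(n)},\qquad(\delta_jV)_{mn}\ll_M\frac{w^{-M}}{n_jp(n)},\label{eq:V1}\\
V_{nn}=Z(n)+O\Bigl(\frac1{n_*p(n)}\Bigr),\qquad(\delta_jV)_{nn}=\partial_jZ(n)+O\Bigl(\frac1{n_*n_jp(n)}\Bigr).\label{eq:V2}
\end{gather}
\end{lem}

\begin{proof}
We begin in one variable. The function $(\phi_n')^2+(2n-1-x^2)\phi_n^2$ has derivative $-2x\phi_n^2$. It is therefore largest at $0$, where it is $O(\sqrt n)$ by Stirling's formula. So $\phi_n\ll n^{-1/4}$ for $x^2\le n/2$. Since also $\|\phi_n\|_\infty^2\le\|\phi_n\|_2\|\phi_n'\|_2\ll\sqrt n$, we have $\phi_n(x)\ll n^{-1/4}(1+|x|)$ everywhere.

The ladder relations say that $u_n=\phi_n+i\phi_{n+1}$ satisfies $u_n'=i\sqrt{2n}\,u_n+x\bar u_n$. Hence $P=u_mu_n$ and $Q=u_m\bar u_n$ satisfy
\begin{equation}\label{eq:PQ}
P'=i\sqrt2(\sqrt m+\sqrt n)P+2x\re Q,\qquad Q'=i\sqrt2(\sqrt m-\sqrt n)Q+2x\re P.
\end{equation}
Here $\re P=\phi_m\phi_n-\phi_{m+1}\phi_{n+1}$ and $\re Q=\phi_m\phi_n+\phi_{m+1}\phi_{n+1}$. Both $P$ and $Q$ are $O((mn)^{-1/4}(1+x^2))$.

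Consider the integral of a Schwartz function against one of $P,\bar P,Q,\bar Q$. By \eqref{eq:PQ}, an integration by parts expresses it through integrals of the same kind, with a gain of $|\sqrt m-\sqrt n|^{-1}$. We do this repeatedly in the variable $x_j$ for which $|\sqrt{m_j}-\sqrt{n_j}|$ is largest. Together with \eqref{eq:w}, this proves the first bound in \eqref{eq:V1}.

Next, \eqref{eq:PQ} gives $(\re P)''+2(\sqrt m+\sqrt n)^2\re P=(2x\re Q)'$. Integrating this against $V$ in the variable $x_j$, we get
\begin{equation}\label{eq:rec}
2(\sqrt{m_j}+\sqrt{n_j})^2(\delta_jV)_{mn}=4(x_j\partial_jV)_{mn}+\bigl(\delta_j(2x_j\partial_jV-\partial_j^2V)\bigr)_{mn}.
\end{equation}
This proves the second bound in \eqref{eq:V1}.

For $m=n$ we have $Q'=2x\re P$. So for any Schwartz function $F$,
\[
2(\partial_jF)_{nn}=\bigl(\delta_j(2x_jF-\partial_jF)\bigr)_{nn}\ll\frac1{n_jp(n)}.
\]
A Schwartz function with integral zero is the divergence of a Schwartz vector field. It therefore suffices to check the first formula in \eqref{eq:V2} for a Gaussian. Mehler's formula gives
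\[
\sum_{n\ge1}t^{n-1}\int e^{-x^2}\phi_n^2\,dx=(2-2t)^{-1/2},
\]
so $\int e^{-x^2}\phi_n^2\,dx=(2\pi n)^{-1/2}(1+O(1/n))$, as required. The second formula in \eqref{eq:V2} now follows from \eqref{eq:rec} and \eqref{eq:V1}, because $\int x_j\partial_jV=-\int V$.
\end{proof}

\section{An eigenvalue expansion}\label{sec:nf}

The next proposition describes every eigenvalue of $H$, including those with a small quantum number.

\begin{prop}\label{prop:nf}
The eigenvalues of $H$ can be labelled by $n\in\N^d$, with multiplicity, so that $\lambda_n=\mu(n)+O(|n|^{-4})$, where
\begin{align}
\mu(n)&=\mu_0(n)+Z(n)+O\Bigl(\frac{|n|^\epsilon}{n_*p(n)}\Bigr),\label{eq:mu}\\
\delta_j\mu(n)&=\omega_j+\partial_jZ(n)+O\Bigl(\frac{n_*^{-1}+|n|^{-1/2+\epsilon}}{n_jp(n)}\Bigr).\label{eq:dmu}
\end{align}
\end{prop}

We use three classes of matrices. Let $q(n)$ be a product of real powers of $|n|,n_1,\dots,n_d$. We write $X\in\mathcal E(q)$, respectively $S\in\mathcal S(q)$, if for all $M,\epsilon>0$
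\[
|X_{mn}|w^M\ll q(n)|n|^\epsilon,\qquad\text{respectively}\qquad\sum_m(|S_{mn}|+|S_{nm}|)w^M\ll q(n)|n|^\epsilon.
\]
Let $\mathcal M_a$ consist of the real symmetric matrices $X\in\mathcal E(p^{-1}|n|^{-a})$ such that $\delta_jX\in\mathcal E(n_j^{-1}p^{-1}|n|^{-a})$ for all $j$. By \eqref{eq:V1}, $V\in\mathcal M_0$.

Let $\overline X$ be the diagonal part of $X$. Define $\Gamma X$ to have zero diagonal and entries $X_{mn}/(\omega\cdot(m-n))$ for $m\ne n$.

\begin{lem}\label{lem:comm}
We have
\begin{equation}\label{eq:incl}
\mathcal S(q)\mathcal E(q'),\ \mathcal E(q')\mathcal S(q)\subset\mathcal E(qq'),\qquad\mathcal E(q)\subset\mathcal S(pq),\qquad\Gamma\mathcal E(q)\subset\mathcal S(pq|n|^{-1/2}).
\end{equation}
If $X\in\mathcal M_a$ and $Y\in\mathcal M_b$, then $[\Gamma X,Y]\in\mathcal M_{a+b+1/2}$.
\end{lem}

\begin{proof}
By \eqref{eq:w}, $q(m)\le w^{O(1)}q(n)$. This and the submultiplicativity of $w$ give the inclusions for products.

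For $t\ge1$, there are $O(t^dp(n))$ vectors $h$ with $|h_j|\le t\sqrt{n_j}$ for all $j$. Apply \eqref{eq:sep} to their differences, with $k$ chosen so that $n_k=|n|$. It shows that the numbers $\omega\cdot h$, one of which is $0$, are $\gg t^{1-d-\epsilon}|n|^{1/2-\epsilon}/p(n)$ apart. Hence
\begin{equation}\label{eq:div}
\sum_{h\ne0,\ |h_j|\le t\sqrt{n_j}}\frac1{|\omega\cdot h|}\ll t^dp(n)|n|^{-1/2+\epsilon}.
\end{equation}
The other two inclusions follow from \eqref{eq:w} by splitting dyadically in $w$.

Now let $S=\Gamma X$. This matrix is antisymmetric, and $\delta_jS=\Gamma\delta_jX$. So $S\in\mathcal S(|n|^{-a-1/2})$ and $\delta_jS\in\mathcal S(n_j^{-1}|n|^{-a-1/2})$. The required bound for $SY$ follows. For its differences we use
\[
(\delta_j(SY))_{mn}=\sum_k(\delta_jS)_{mk}Y_{k+e_j,n+e_j}+\sum_kS_{mk}(\delta_jY)_{kn}+\sum_{k:\,k_j=1}S_{m+e_j,k}Y_{k,n+e_j}.
\]
The first two sums gain a factor $n_j^{-1}$ by \eqref{eq:incl}. So does the third, since $n_j\le w(k,n+e_j)^2$ when $k_j=1$. Finally, $-YS$ is the transpose of $SY$.
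\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nf}]
Consider $H'=H_0+D+X$, where $D\in\mathcal M_0$ is diagonal, $X\in\mathcal M_a$ with $a\ge0$, and both are bounded. Put $S=\Gamma X\in\mathcal S(|n|^{-1/2})$. For each $M$, the row and column sums of $|S_{mn}|w^M$ are bounded. Their supremum is a submultiplicative norm which dominates the operator norm. Hence $e^{tS}$ is orthogonal and lies in $\mathcal S(1)$, uniformly for $|t|\le1$.

Since $[S,H_0]=\overline X-X$ is bounded, $e^{tS}$ preserves the domain of $H_0$. Taylor's formula gives
\[
e^SH'e^{-S}=H'+\sum_{k=1}^3\frac{\ad_S^kH'}{k!}+\frac16\int_0^1(1-t)^3e^{tS}(\ad_S^4H')e^{-tS}\,dt.
\]
Here $\ad_SH'=\overline X-X+[S,D+X]$, so $\ad_S^kH'\in\mathcal M_{a+(k-1)/2}$ by Lemma \ref{lem:comm}. The integral is symmetric and lies in $\mathcal E(p^{-1}|n|^{-a-3/2})$, hence in $\mathcal M_{a+1/2}$. Therefore
\[
e^SH'e^{-S}=H_0+(D+\overline X)+X',\qquad X'\in\mathcal M_{a+1/2}.
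\]
The matrix $X'$ is bounded, by \eqref{eq:incl}.

Start from $D=0$ and $X_0=V$, and apply this step nine times. We obtain $X_i\in\mathcal M_{i/2}$ such that $H$ is unitarily equivalent to $H_0+\sum_{i=0}^8\overline{X_i}+X_9$. Define
\[
\mu(n)=\mu_0(n)+\sum_{i=0}^8(X_i)_{nn}.
\]
Then \eqref{eq:dmu} follows from \eqref{eq:V2}. By \eqref{eq:incl},
\[
|\langle X_9f,f\rangle|\le\sum_n|f_n|^2\sum_m|(X_9)_{mn}|\le C\sum_n|n|^{-4}|f_n|^2.
\]
The min--max principle places the ordered eigenvalues of $H$ between the increasing rearrangements of $\mu(n)\pm C|n|^{-4}$. As $\mu(n)\asymp|n|$ for large $|n|$, this gives the labelling.

It remains to prove \eqref{eq:mu}. The terms with $i\ge2$ are $O(|n|^{-1+\epsilon}/p(n))$, so only $X_1$ needs attention. The bound $X_1\in\mathcal M_{1/2}$ suffices if $n_*\le|n|^{1/2}$, so assume that $n_*>|n|^{1/2}$. The expansion above gives $X_1=\frac12[\Gamma V,V+\overline V]$ modulo $\mathcal E(p^{-1}|n|^{-1})$. The diagonal entries of this main term are
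\[
-\sum_{h\ne0}\frac{V_{n+h,n}^2}{\omega\cdot h}.
\]
By the rapid decay in $w$, we may restrict the sum to $|h_j|\le|n|^\epsilon\sqrt{n_j}$. Now combine $h$ with $-h$. The pair $(n+h,n)$ is the translate of $(n,n-h)$ by $h$, so \eqref{eq:V1} gives
\[
V_{n+h,n}^2-V_{n,n-h}^2\ll p(n)^{-2}\sum_j\frac{|h_j|}{n_j}\ll|n|^\epsilon p(n)^{-2}n_*^{-1/2}.
\]
By \eqref{eq:div}, the sum is $O(|n|^{-1/2+\epsilon}n_*^{-1/2}/p(n))$. This proves \eqref{eq:mu}.
\end{proof}

\section{The correlation away from the boundary}\label{sec:bulk}

In this section $d\in\{3,4\}$ and $\kappa\ne0$. For large $L$ put $A=L^{d/2-1}$. To a pair of labels $n,n+h$ we attach
\[
x=\frac nL,\qquad\eta=\frac hL,\qquad\sigma=L^{d/2}\omega\cdot h,\qquad z=z(n,h)=L^{d-1}\bigl(\mu(n+h)-\mu(n)\bigr).
\]
Let $\Omega=\{(x,\eta):x,\,x+\eta\in(0,\infty)^d,\ \eta\ne0\}$. Let $\m$ be the measure $\omega_d^{-1}dx\,d\eta'$ on the part of $\Omega$ where $\omega\cdot\eta=0$.

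\begin{prop}\label{prop:bulk}
For every $\Phi\in C_c(\Omega\times\R)$,
\[
\lim_{L\to\infty}L^{-d}\sum_{n,h}\Phi(x,\eta,z)=\iint\Phi\,d\m\,dz.
\]
\end{prop}

\begin{proof}
Write the sum, with its factor $L^{-d}$, as $\int\Phi\,d\nu_L$. Put $g(x,\eta)=Z(x+\eta)-Z(x)$ and $\theta_j=\partial g/\partial x_j$. The Hessian of $Z/\kappa$ is positive definite, so the $\theta_j$ have no common zero in $\Omega$. By Proposition \ref{prop:nf}, uniformly on compact subsets of $\Omega$,
\begin{equation}\label{eq:z}
z=A(\sigma+g+o(1)),\qquad z(n+e_j,h)-z(n,h)=\frac AL(\theta_j+o(1)).
\end{equation}
By Lemma \ref{lem:lat}(ii), the points $(\eta',\sigma)$ form a lattice of covolume $\omega_d/A$ with a fundamental cell of diameter $o(1)$.

The measures $\nu_L$ are locally bounded. To see this, restrict $(x,\eta)$ to a small box on which some $|\theta_j|\gg1$, and let $z=O(1)$. Then $\sigma=O(1)$, which allows $O(A)$ values of $h$. For each of them, \eqref{eq:z} allows $O(L/A)$ labels $n$ on each of the $O(L^{d-1})$ lattice lines parallel to $e_j$. It therefore suffices to identify an arbitrary vague limit point $\nu$ of $\nu_L$.

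Let $\psi\in C_c^\infty(\Omega)$, $f\in C_c(\R)$ and $\chi(z)=\int_{-\infty}^zf$. For fixed $h$, summation by parts gives
\[
\sum_n\psi(x,\eta)\bigl(\chi(z(n+e_j,h))-\chi(z(n,h))\bigr)=-\frac1L\sum_n\frac{\partial\psi}{\partial x_j}(x,\eta)\chi(z(n,h))+O(L^{d-2}).
\]
Fix $C>1+\sup|g|$, the supremum being over the support of $\psi$. For large $L$, the left side vanishes unless $|\sigma|\le C$. We sum over these $h$ and divide by $AL^{d-1}$.

On the right, \eqref{eq:z} shows that $\chi(z)=1_{\sigma+g>0}\int f$ unless $\sigma+g=o(1)$. So the right side becomes a Riemann sum in $(x,\eta',\sigma)$, and its limit is
\begin{equation}\label{eq:rhs}
-\int f\cdot\int\frac{\partial\psi}{\partial x_j}\,(C+g)\,d\m=\int f\cdot\int\psi\,\theta_j\,d\m.
\end{equation}

If $d=3$, then $A/L\to0$ and the left side tends to $\int\psi\,\theta_jf(z)\,d\nu$. Thus $\theta_j\,d\nu=\theta_j\,d\m\,dz$ for every $j$, and we are done.

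If $d=4$, then $A=L$, and we obtain instead
\begin{equation}\label{eq:per}
\int\psi(x,\eta)\Bigl(\int_z^{z+\theta_j}f\Bigr)d\nu=\int f\cdot\int\psi\,\theta_j\,d\m.
\end{equation}
Take $f\ge0$ equal to $1$ on a long interval, and take $\psi\ge0$ supported where $\theta_j$ has a fixed sign. This shows that, on every bounded range of $z$, the projection of $\nu$ to $\Omega$ is absolutely continuous with respect to $\m$. Hence $\nu=\int\nu_{x,\eta}\,d\m$ for Radon measures $\nu_{x,\eta}$ on $\R$. Taking $f=F'$ with $F\in C_c^1(\R)$ shows that almost every $\nu_{x,\eta}$ is invariant under translation by each $\theta_j(x,\eta)$.

For $(a,b)\in\Z^2\setminus\{0\}$, the function $a\partial_1Z+b\partial_2Z=-\frac Z2(a/x_1+b/x_2)$ is unbounded on the simplex $\omega\cdot x=1$. So the analytic function $a\theta_1+b\theta_2$ is not identically zero on $\omega\cdot\eta=0$, and it vanishes only on an $\m$-null set. Thus $\theta_1$ and $\theta_2$ generate a dense subgroup of $\R$ almost everywhere, and $\nu_{x,\eta}$ is a multiple of Lebesgue measure. By \eqref{eq:per}, the multiple is $1$.
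\end{proof}

\section{Small differences and small quantum numbers}\label{sec:small}

We keep $d\in\{3,4\}$. Given scales $1\le N_1\le\dots\le N_d=N$, put $y(n)=(n_j/N_j)_j$ and
\begin{equation}\label{eq:A}
\tau=(N_1\cdots N_d)^{-1/2},\qquad A=\tau N_1\cdots N_{d-1}=\frac1{\tau N}\le N_1^{1/2}N^{(d-3)/2}.
\end{equation}
Note that $N^{1-d}\le\tau/A$ and $A^{1/d}\le N^{1/4}$. Ordering the scales is harmless, since \eqref{eq:D} is symmetric in the coordinates.

\begin{lem}\label{lem:near}
Let $\kappa\ne0$, and fix $C>0$ and a closed cube $\mathcal Q\subset(0,\infty)^d$. Suppose that $N_1\ge N^{3/10}$ and $A\ge N^{1/10}$. For $0<\rho\le1$, the number of pairs $m\ne n$ with
\[
y(m),y(n)\in\mathcal Q,\qquad|y(m)-y(n)|\le\rho,\qquad|\mu(m)-\mu(n)|\le CN^{1-d}
\]
is $O_{C,\mathcal Q}\bigl(N_1\cdots N_d\,(1+A/N_1)(\rho+N^{-1/50})\bigr)$.
\end{lem}

\begin{proof}
We may assume that $N$ is large. For $y(n)\in\mathcal Q$, \eqref{eq:dmu} reads
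\begin{equation}\label{eq:step}
\delta_j\mu(n)=\omega_j+\frac\tau{N_j}\bigl(\partial_jZ(y(n))+O(N^{-3/10})\bigr).
\end{equation}
Consider a pair being counted, and put $h=m-n$ and $\eta=y(h)$. Summing \eqref{eq:step} along a lattice path from $n$ to $m$ gives $|\omega\cdot h|/\tau\ll|\eta|+1/A$. So the vector $v=v(h)$ of Lemma \ref{lem:lat} satisfies
\[
N^{-\epsilon}A^{-1/d}\ll|v|\ll|\eta|+1/A.
\]
It follows that $|v|\ll|\eta|$ and $|\eta|\gg N^{-1/4-\epsilon}$.

Fix $h$. On $\mathcal Q\cap(\mathcal Q-\eta)$, the function $g(y)=Z(y+\eta)-Z(y)$ has $|\nabla g|\gg|\eta|$, and its second derivatives are $O(|\eta|)$. We can therefore cut this set into $O(1)$ boxes, on each of which some $\partial_jg$ has a fixed sign and size $\gg|\eta|$.

In such a box, \eqref{eq:step} shows that $\mu(n+h)-\mu(n)$ is monotone in $n_j$, with steps $\gg\tau|\eta|/N_j$. Each lattice line parallel to $e_j$ thus contains $O(1+N_j/(A|\eta|))$ admissible labels. The number of admissible $n$ is therefore
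\[
\ll N_1\cdots N_d\Bigl(\frac1{N_1}+\frac1{A|\eta|}\Bigr)\ll N_1\cdots N_d\Bigl(1+\frac A{N_1}\Bigr)\frac1{A|v|}.
\]
Summing over $h$ by \eqref{eq:recip} completes the proof.
\end{proof}

By Proposition \ref{prop:nf}, the rescaled eigenvalues satisfy $\xi_n=c_\omega\mu(n)^d+O(1/|n|)$. For a finite set $\mathcal X$ of labels, define
\begin{equation}\label{eq:norm}
\|\mathcal X\|_\ell=\Bigl(\sum_{i\in\Z}\#\{n\in\mathcal X:\ i\le\xi_n<i+1\}^\ell\Bigr)^{1/\ell}.
\end{equation}
This is monotone and subadditive in $\mathcal X$. By Cauchy--Schwarz, $\mathcal X\times\mathcal X'$ contains $O_s(\|\mathcal X\|_2\|\mathcal X'\|_2)$ pairs with $|\xi_m-\xi_n|\le s$.

\begin{lem}\label{lem:edge}
Let $0<\alpha\le1$. The number of pairs with $|m|,|n|\le CL$, $n_*\le\alpha L$ and $|\xi_m-\xi_n|\le s$ is $O_{C,s}(\alpha^{1/100}L^d)$ if $\kappa\ne0$. It is $O_{C,s}(\alpha^{1/100}L^{d+\epsilon})$ if $\kappa=0$ and $d=3$.
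\end{lem}

\begin{proof}
Let $\mathcal B=\N^d\cap\prod_j[N_j,2N_j)$ be a dyadic box, so that $\#\mathcal B=A^2N^2\le N_1N^{d-1}$. We claim that, for $\kappa\ne0$,
\begin{equation}\label{eq:box}
\|\mathcal B\|_2^2\ll N^d(N_1/N)^{1/25}.
\end{equation}
The left side is at most the number of pairs in $\mathcal B$ with $\mu(m)-\mu(n)\ll N^{1-d}$.

If $N_1\ge N^{3/10}$ and $A\ge N^{1/10}$, then Lemma \ref{lem:near} and \eqref{eq:A} bound this number by $O(N^{d-1}(N_1+A))=O(N^d(N_1/N)^{1/2})$.

Otherwise $A\le N^{(d-3)/2+3/20}$. By \eqref{eq:mu}, the difference $h=m-n$ satisfies $\omega\cdot h\ll N^\epsilon\tau+N^{1-d}$. Lemma \ref{lem:lat}(i) leaves $O(N^\epsilon(1+A))$ choices of $h$. Hence $\|\mathcal B\|_2^2\ll N^{2+\epsilon}(1+A)^3\ll N^{d-1/20+\epsilon}$, which proves \eqref{eq:box}.

If $\kappa=0$ and $d=3$, then \eqref{eq:mu} gives $\omega\cdot h\ll N^\epsilon\tau/N_1+N^{1-d}$. As $A\le N_1$, there are $O(N^\epsilon)$ choices of $h$. So \eqref{eq:box} holds in this case with an extra factor $N^\epsilon$.

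For given $N$ and $N_1=2^{-i}N$, there are $O((i+1)^d)$ dyadic boxes. If such a box meets $\{n_*\le\alpha L\}$, then $(N_1/N)^{1/50}\le(\alpha L/N)^{1/100}2^{-i/100}$. Summing the square roots of \eqref{eq:box}, we get
\[
\|\{|n|\le CL\}\|_2\ll L^{d/2},\qquad\|\{|n|\le CL,\ n_*\le\alpha L\}\|_2\ll\alpha^{1/100}L^{d/2},
\]
with an extra factor $L^\epsilon$ when $\kappa=0$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Write $T=c_\omega L^d$. All labels with $\xi_n\le T$ satisfy $|n|\ll L$.

Assume first that $\kappa\ne0$, and fix small $\alpha,\rho>0$. By Lemma \ref{lem:edge}, the pairs in which some quantum number is at most $\alpha L$ contribute $O(\alpha^{1/100})$ to $R_T(s)$. Among the other pairs, those with $|h|\le\rho L$ contribute $O_\alpha(\rho)+o(1)$, by Lemma \ref{lem:near} with all $N_j=L$.

For the remaining pairs, $(x,\eta)$ lies in a compact subset of $\Omega$. For bounded $z$ we have
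\begin{equation}\label{eq:unfold}
\xi_n/T=(\omega\cdot x)^d+o(1),\qquad\xi_{n+h}-\xi_n=\varrho(\omega\cdot x)z+o(1),\qquad\varrho(t)=d\,c_\omega t^{d-1}.
\end{equation}
Proposition \ref{prop:bulk} shows that their contribution tends to $c_\omega^{-1}$ times the $d\m\,dz$-measure of the region
\[
x,\,x+\eta\in[\alpha,\infty)^d,\qquad|\eta|\ge\rho,\qquad\omega\cdot x\le1,\qquad\varrho(\omega\cdot x)|z|\le s,
\]
whose boundary has measure zero.

Now let $\rho\to0$, and then $\alpha\to0$. The image of Lebesgue measure on $(0,\infty)^d$ under $x\mapsto\omega\cdot x$ has density $\varrho$. Therefore
\[
\lim_{T\to\infty}R_T(s)=\frac1{c_\omega}\int_0^1\varrho(t)^2\,\frac{2s}{\varrho(t)}\,dt=2s.
\]

Assume next that $d=3$ and $\kappa=0$. By Lemma \ref{lem:edge} with $\alpha=L^{-1/10}$, the pairs involving a label with $n_*\le L^{9/10}$ contribute $o(1)$, both for $H$ and for $H_0$. For the other labels, \eqref{eq:mu} gives $\mu(n)-\mu_0(n)\ll L^{-9/4+\epsilon}$, so $\xi_n=\xi_n^0+o(1)$. The pair counts are monotone in $s$ and $T$. Hence Poissonian pair correlation for $H$ would imply the same for $H_0$, contrary to Lemma \ref{lem:H0}. \qed

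\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Put $L=\hbar^{\gamma-1}$, so that $T=c_\omega L^d$. We use Sj\"ostrand's description of the semi-excited states \cite{Sj}; see also \cite{CV}. It applies because the $\omega_j$ are rationally independent. For $0<\gamma<1$ and $M>0$, it provides a real polynomial
\[
F(y,\hbar)=\omega\cdot y+\tfrac12\langle By,y\rangle+\hbar\,b_1\cdot y+b_2\hbar^2+O(|(y,\hbar)|^3)
\]
such that the eigenvalues of size $O(\hbar^\gamma)$ are, with multiplicity, $F(\hbar(n-\frac12\mathbf 1),\hbar)+O(\hbar^M)$. Here $n\in\N^d$, $|n|\ll L$ and $\mathbf 1=(1,\dots,1)$.

In this section we write $Z(y)=\frac12\langle By,y\rangle$. Since $\gamma>(d-1)/d$, we have $\hbar=o(L^{-d})$, and hence $\hbar^2L^3=o(L^{1-d})$. Completing the square gives a fixed $n_0\in\R^d$ such that, uniformly,
\[
\xi_n=c_\omega\mu(n)^d+o(1),\qquad\mu(n):=\mu_0(n)+\hbar Z(n-n_0).
\]
If $\gamma>d/(d+1)$, then $\hbar L^2=o(L^{1-d})$ and $\xi_n=\xi_n^0+o(1)$. As $T$ takes all large values, the last assertion of the theorem follows from Lemma \ref{lem:H0}. From now on $\gamma<d/(d+1)$.

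At a scale $1\le N\ll L$, put $\tau=\hbar N^2$ and $A=\hbar N^{d+1}=o(N)$. To labels $n,n+h_1,\dots,n+h_k$ we attach $x=n/N$, $\eta_i=h_i/N$, $\sigma_i=\omega\cdot h_i/\tau$ and
\begin{equation}\label{eq:zi}
z_i=N^{d-1}\bigl(\mu(n+h_i)-\mu(n)\bigr)=A\bigl(\sigma_i+\langle B\eta_i,x-n_0/N\rangle+Z(\eta_i)\bigr).
\end{equation}
The vectors $v_i=(\eta_i',\sigma_i)$ belong to the lattice $\Lambda$ of Lemma \ref{lem:lat} with all $N_j=N$. Let $J_j=\|\eta_1'\wedge\dots\wedge\eta_j'\|$. We first bound the number of tuples for which $J_k$ is small.

\begin{lem}\label{lem:deg}
Fix $a,C>0$ and $1\le k\le\max(1,d-2)$, and suppose that $N^a\le A\le N$. For $0<\rho\ll1$, the number of tuples $(n,h_1,\dots,h_k)$ with the $h_i$ distinct and nonzero, and with
\[
|x|,|\eta_i|,|z_i|\le C,\qquad J_k\le\rho,
\]
is $O_{a,C}\bigl(N^d(\rho^{1/2}+N^{-b})\bigr)$ for some $b=b(a,d)>0$.
\end{lem}

\begin{proof}
We may assume that $N$ is large. By \eqref{eq:zi}, the $v_i$ are bounded. Moving $n$ within a unit cube changes each $z_i$ by $O(1)$. Comparing with volume, we see that for fixed $h_1,\dots,h_j$ the number of admissible $n$ is
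\begin{equation}\label{eq:ncount}
O\bigl(N^d/(A^jJ_j)\bigr).
\end{equation}

If $k=1$, then \eqref{eq:zi} gives $|v_1|\ll J_1+1/A$, and hence $|v_1|\ll J_1$ by Lemma \ref{lem:lat}(ii). The result follows from \eqref{eq:ncount} and \eqref{eq:recip}.

Now let $2\le k\le d-2$. Reorder the $v_i$ so that $v_1,\dots,v_j$ is a basis of their span. Let $\Lambda'$ be the intersection of this span with $\Lambda$, and let $\Delta$ be its covolume. Put
\[
\vartheta=J_j/\|v_1\wedge\dots\wedge v_j\|\in[0,1].
\]
This number depends only on $\Lambda'$, and $J_j\ge\Delta\vartheta$. Since $\Lambda'$ contains $j$ independent bounded vectors, we have $\Delta\ll1$, and $\Lambda'$ has $O(1/\Delta)$ bounded vectors.

\emph{Step 1: counting the lattices $\Lambda'$.} Let $AN^{-d}\le t\le1$. We claim that the number of $\Lambda'$ of rank $j$ with $\Delta\le\Delta_0$ and $\vartheta\le t$ is
\begin{equation}\label{eq:sub}
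O\bigl(N^\epsilon A^j\Delta_0^d\,t^{d-j}\bigr).
\end{equation}
Apply the map $(\eta',\sigma)\mapsto(A/t)^{1/d}(\eta',t\sigma)$. The image of $\Lambda'$ has covolume $O(A^{j/d}\Delta_0t^{1-j/d})$. The image of $\Lambda$ consists of the vectors $(h'/K,K^{d-1}\omega\cdot h)$, where $K=N(t/A)^{1/d}\in[1,N]$. By Lemma \ref{lem:lat}(ii), it equals $G\Z^d$ with $\|G^{\pm1}\|\ll N^\epsilon$.

By a theorem of Schmidt \cite{Sch68}, for $1\le j<d$ the lattice $\Z^d$ has $O(Y^d)$ primitive sublattices of rank $j$ and covolume at most $Y$. This proves \eqref{eq:sub}. For $t=AN^{-d}$ the bound is $O(N^{\epsilon-d})$, so we always have $\vartheta>AN^{-d}$.

\emph{Step 2: small $\Delta\vartheta$.} Restrict $\Delta$ and $\vartheta$ to dyadic ranges. By \eqref{eq:ncount} and \eqref{eq:sub}, the number of tuples is
\[
\ll N^\epsilon A^j\Delta^d\vartheta^{d-j}\cdot\Delta^{-k}\cdot\frac{N^d}{A^j\Delta\vartheta}\ll N^{d+\epsilon}\Delta\vartheta,
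\]
because $j\le k\le d-2$. Fix $\beta>0$, small in terms of $a$ and $d$. Then the tuples with $\Delta\vartheta\le N^{-\beta}$ contribute $O(N^{d-\beta+\epsilon})$. For all other tuples, $\Delta$ and $J_j$ exceed $N^{-\beta}$.

\emph{Step 3: the case $j=k$.} The number $J_k$ is the product of the distances from each $\eta_i'$ to the span of its predecessors. These spans have codimension at least two in $\R^{d-1}$, so $J_k^{-3/2}$ is locally integrable. A fundamental cell of $\Lambda$ has diameter $o(N^{-\beta})$. Hence, for $r\ge N^{-\beta}$, there are $O(A^kr^{3/2})$ choices of $v_1,\dots,v_k$ with $J_k\le r$. Summing \eqref{eq:ncount} over dyadic $r\ll\rho$ gives $O(N^d\rho^{1/2})$.

\emph{Step 4: the case $j<k$.} Write $h_{j+1}=\sum_{i\le j}r_ih_i$. By Cramer's rule in $\Lambda'$, the $r_i$ are rational, with numerators and a common denominator of size $O(1/\Delta)=O(N^\beta)$. So there are $O(N^{d\beta})$ possible vectors $r$. Fix one. By \eqref{eq:zi},
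\[
P_r:=\sum_{i\le j}(r_i^2-r_i)Z(\eta_i)+\sum_{i<l\le j}r_ir_l\langle B\eta_i,\eta_l\rangle=\frac1A\Bigl(z_{j+1}-\sum_{i\le j}r_iz_i\Bigr)\ll\frac{N^\beta}A.
\]
Since $h_{j+1}\notin\{0,h_1,\dots,h_j\}$, one of the numbers $r_i^2-r_i$ and $r_ir_l$ is nonzero, and hence of size $\gg N^{-2\beta}$. Each $\eta_i$ lies within $O(N^{1-d})$ of $\omega^\perp$. Moreover, $Z$ does not vanish identically on $\omega^\perp$, because $\det B\ne0$ and $d\ge3$.

Thus $P_r$, viewed as a quadratic form on $(\omega^\perp)^j$, has norm between constant multiples of $N^{-2\beta}$ and $N^{2\beta}$. On the fundamental cell of $\Lambda^j$ at an admissible $(v_1,\dots,v_j)$, it is $O(N^{2\beta+\epsilon}A^{-1/d})$. In a bounded set, a quadratic form of norm one has modulus at most $u$ on a set of volume $O(u^{1/2})$. So there are $O(A^jN^{2\beta+\epsilon}A^{-1/(2d)})$ admissible $(v_1,\dots,v_j)$.

Each of $h_{j+2},\dots,h_k$ can be chosen in $O(1/\Delta)=O(N^\beta)$ ways. By \eqref{eq:ncount}, this case contributes $O(N^{d+(2d+3)\beta+\epsilon-a/(2d)})$, which is acceptable for small $\beta$.
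\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:B}]
Let $k=\ell-1$. We first discard the low-lying eigenvalues. For dyadic $N\ll L$, let $\mathcal X_N=\{n\in\N^d:N\le|n|<2N\}$. Two labels in $\mathcal X_N$ with $|\xi_m-\xi_n|\le1$ satisfy $\mu(m)-\mu(n)\ll N^{1-d}$.

If $A\ge N^a$, apply Lemma \ref{lem:deg} to tuples of each length up to $\ell$, with $\rho$ a large constant. In the notation \eqref{eq:norm}, this gives $\|\mathcal X_N\|_\ell^\ell\ll N^d$.

If $A<N^a$, then $N<\hbar^{-1/(d+1-a)}$, and Lemma \ref{lem:lat}(i) gives $\|\mathcal X_N\|_\ell^\ell\ll N^{d+2a\ell}$. Since $1-\gamma>1/(d+1)$, we can fix $a$ so small that this is $O(L^{d-a})$. Summing over $N$, we get for each fixed $\alpha>0$
\[
\|\{|n|\le\alpha L\}\|_\ell\ll(\alpha L)^{d/\ell}+o(L^{d/\ell}).
\]
By H\"older's inequality, the tuples with $|n|\le\alpha L$ contribute $O(\alpha^{d/\ell})+o(1)$ to $R_{\ell,T}(\mathcal I)$.

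Now take $N=L$, so that $A=\hbar^{(d+1)\gamma-d}$ is a positive power of $L$. By Lemma \ref{lem:deg}, the remaining tuples with $J_k\le\rho$ contribute $O_\alpha(\rho^{1/2})+o(1)$.

For the other tuples, let $\Phi(x,\eta_1,\dots,\eta_k,z_1,\dots,z_k)$ be continuous and compactly supported in $\{J_k>0\}$. Fix the $h_i$. A unit step in $n$ changes each $z_i$ by $O(A/L)=o(1)$. So by \eqref{eq:zi} and \eqref{eq:ncount}, uniformly in the $h_i$,
\[
\frac{A^k}{L^d}\sum_n\Phi=\iint\Phi\,\prod_{i=1}^k\delta\bigl(\sigma_i+\langle B\eta_i,x\rangle+Z(\eta_i)\bigr)\,dx\,dz+o(1),
\]
where $\delta$ is the Dirac mass. The vectors $B\eta_i$ are uniformly independent on the support of $\Phi$, so the integral is continuous in $(\eta_i,\sigma_i)_i$. By Lemma \ref{lem:lat}(ii), the sum over the $h_i$ is then a Riemann sum in $(\eta_i',\sigma_i)_i$. Integrating out the $\sigma_i$, we find
\[
L^{-d}\sum_{n,h_1,\dots,h_k}\Phi\longrightarrow\omega_d^{-k}\int_{\omega\cdot\eta_1=\dots=\omega\cdot\eta_k=0}\Phi\,dx\,d\eta_1'\cdots d\eta_k'\,dz.
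\]

Finally, we use \eqref{eq:unfold} as in Section \ref{sec:A}, and let $\rho\to0$ and then $\alpha\to0$. This gives
\[
\lim_{\hbar\to0}R_{\ell,T}(\mathcal I)=\frac1{c_\omega}\int_0^1\varrho(t)^{k+1}\,\frac{\vol\mathcal I}{\varrho(t)^k}\,dt=\vol\mathcal I.\qedhere
\]
\end{proof}

\end{document}
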